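\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{sublemma}{Sublemma}[lemma]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\am}{\mathfrak{m}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title[Universality of nonabelian cohomology]{Universality of
nonabelian cohomology with coefficients in connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{nonabelian cohomology, semisimple group, unramified
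cohomology, valuation.}

\subjclass[2020]{11E72; 12G05; 14E08; 20G15.}

\begin{abstract}
We study which classes in mod $2$ Galois cohomology are values of
unramified invariants of the nonabelian cohomology $H^1(K,G)$, where
$G$ is a connected semisimple group. When $K$ is the function field of
a smooth projective variety over $\overline{\FF}_p$, $p$ odd, we show
that every unramified class of degree at least $4$ is such a value.
When the ground field is any other algebraically closed field of
characteristic not $2$, we show that this fails, but that it holds for
all classes which are unramified at every valuation of $K$. When the
characteristic is zero, we deduce that the unramified cohomology of the
classifying space of a connected semisimple group can be arbitrarily
large in every degree at least $4$. The proofs rest on a linear algebra
criterion for an invariant of a central quotient of $\SL_2^n$ to be
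unramified.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%% Section 1

\section{Introduction}

If a group $\Gamma$ acts on a group $G$, the classes of $1$-cocycles
$\Gamma\to G$ form the nonabelian cohomology set $H^1(\Gamma,G)$. An
and Wang \cite{AW} proved that for a connected Lie group $G$ this set
is finite when $\Gamma$ is finite, and that every class comes from a
compact torus when $\Gamma$ is finite cyclic. These results extend
classical theorems on the Galois cohomology of real algebraic groups.
If $\Gamma=\Gamma_K$ is the absolute Galois group of a general field
$K$ and $G$ is an algebraic group, the corresponding set $H^1(K,G)$ is
usually infinite. One then asks whether it can be described by
independent parameters. This is Noether's problem, and the standard
obstructions are the unramified invariants of $H^1(K,G)$. The subject
of this paper is how rich these obstructions can be when $G$ is
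connected.

We fix an algebraically closed field $k$ of characteristic not $2$.
Algebraic groups are defined over $k$. Fields other than residue fields
contain $k$, and $H^m(K)$ means $H^m(\Gamma_K,\ZZ/2\ZZ)$. The group
$H^m_\nr(K/k)$ consists of the classes with zero residue at all
discrete valuations of $K$ which are trivial on $k$. An
\emph{invariant} of $G$ of degree $m$ is a family of maps
$I:H^1(K,G)\to H^m(K)$ which is natural in $K$. It is \emph{unramified}
if it takes values in $H^m_\nr(K/k)$ for all $K$. We write $k(BG)$ for
the field of $G$-invariant rational functions on a generically free
representation of $G$. A nonzero unramified invariant of positive
degree prevents $k(BG)$ from being rational.

For finite groups such obstructions were found by Saltman \cite{Sa},
Bogomolov \cite{Bo} and Peyre \cite{Pe}. Bogomolov and Tschinkel
\cite{BT} then showed that finite groups are universal: over
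$\overline{\FF}_p$, unramified classes of function fields are induced
from unramified classes of finite groups. The results on connected
groups point the other way. In characteristic zero the unramified
cohomology of $k(BG)$ vanishes in degree $2$ \cite{Bo}, and it vanishes
in degree $3$ when all simple factors of $G$ are of one Dynkin type, by
work of Merkurjev and Baek (see \cite{Me2,Ba} and the references
there). The stable rationality of $k(BG)$ for connected $G$ is recorded
as an open problem in \cite{Ba}.

Our first theorem says that from degree $4$ on, connected groups are
universal as well.

\begin{theorem}\label{Fp}
Let $k=\overline{\FF}_p$, let $K$ be the function field of a smooth
projective variety over $k$, and let $\alpha\in H^m(K)$, $m\geq4$. The
following are equivalent.\\
(i) $\alpha\in H^m_\nr(K/k)$;\\
(ii) There are a connected semisimple group $G$, an unramified
invariant $I$ of $G$, and a class $\xi\in H^1(K,G)$ such that
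$I(\xi)=\alpha$.
\end{theorem}

For other ground fields, the valuations which are nontrivial on $k$
have to be taken into account. Let $\OO$ be any valuation ring of $K$,
with maximal ideal $\am$. Its residue characteristic is allowed to be
$2$. We call $\alpha\in H^m(K)$ \emph{unramified at $\OO$} if it is a
sum of symbols, each of which has all its entries in $\OO^\times$ or
has an entry in $1+\am$. We call $\alpha$ \emph{absolutely unramified}
if this holds for every $\OO$.

\begin{theorem}\label{universal}
Let $K$ be any field containing $k$, and let $\alpha_1,\dots,\alpha_s$
be absolutely unramified classes of degrees at least $4$. Then there
are a central quotient $G$ of some $\SL_2^n$, unramified invariants
$I_1,\dots,I_s$ of $G$, and $\xi\in H^1(K,G)$ such that
$I_j(\xi)=\alpha_j$ for all $j$. The class $\xi$ may be represented by
a homomorphism from $\Gamma_K$ to a finite $2$-subgroup of $G$ of
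nilpotency class at most $2$.
\end{theorem}

The groups which occur are attached to linear algebra data. To an
$\FF_2$-vector space $V$ and a subspace $R\subset\Lambda^2V$ we attach
a central quotient $G(V,R)$ of a power of $\SL_2$, and to
$\gamma\in\Lambda^mV$ an invariant $I_\gamma$ of $G(V,R)$ (see Sections
2 and 3). The main step is the following criterion.

\begin{theorem}\label{criterion}
Let $m\geq4$. If $\gamma\in\Lambda^mM+R\wedge\Lambda^{m-2}V$ for every
hyperplane $M$ of $V$, then $I_\gamma$ is unramified.
\end{theorem}

Conditions of this kind are used for finite groups in \cite{Bo,Pe}.
There a discrete valuation visibly defines a hyperplane of $V$, because
the vectors of $V$ are invariants of degree $1$. A connected group has
no such invariants, and the hyperplane has to be recovered from Brauer
classes alone.

In characteristic zero we obtain

\begin{theorem}\label{large}
Let $\mathrm{char}\,k=0$ and $N\geq4$. There is a connected semisimple
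group $G$ such that $\dim H^m_\nr(k(BG)/k)\geq\binom{N}{m}$ for all
$m\geq4$.
\end{theorem}

In particular $k(BG)$ is not retract rational for such $G$. The last
theorem shows that the hypothesis on $k$ in Theorem \ref{Fp} is
necessary. It is equally necessary in the theorem of Bogomolov and
Tschinkel.

\begin{theorem}\label{sharp}
Suppose $k$ is not algebraic over a finite field, and let $m\geq1$.
There are an abelian variety $X$ over $k$ and a class in
$H^m_\nr(k(X)/k)$ which is not a value of any unramified invariant of
any connected reductive group or finite group.
\end{theorem}

We do not treat odd primes, and the method gives nothing for simple or
simply connected groups.

The paper is arranged as follows. Section 2 collects the facts we quote
and defines $G(V,R)$. Theorem \ref{criterion} is proved in Section 3.
Its key ingredient is an identity in the Witt ring, obtained by adding
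the norm forms of a $3\times3$ array of quaternion algebras first by
rows and then by columns. In Section 4 we attach valuations to certain
linear forms on $H^m(K)$, and prove Theorems \ref{universal} and
\ref{Fp}. Theorems \ref{large} and \ref{sharp} are proved in Section 5.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%% Section 2

\section{Preliminaries on invariants of nonabelian cohomology}

Let $L$ be a field containing $k$. We write cup products by
juxtaposition, $(a)$ for the class of $a\in L^\times$ in
$H^1(L)=L^\times/L^{\times2}$, and $(a_1,\dots,a_m)$ for the symbol
$(a_1)\cdots(a_m)$. Since $-1$ is a square, we have $(a,a)=0$, and
$2=0$ in the Witt ring of $L$. Divisibility always refers to the
commutative ring $H^*(L)$.

\begin{fact}[\cite{Vo}]\label{F:Milnor}
$H^*(L)$ is the quotient of the exterior algebra of the $\FF_2$-vector
space $L^\times/L^{\times2}$ by the ideal generated by the elements
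$a\wedge(1-a)$, $a\neq0,1$.
\end{fact}

\begin{fact}[\cite{La}, Chapter III; \cite{Ar}]\label{F:quaternion}
(i) If $q_1$, $q_2$ and $q_1+q_2$ are symbols in $H^2(L)$, then
$q_1=(w,z_1)$ and $q_2=(w,z_2)$ for some $w,z_1,z_2$;\\
(ii) If $(a,b)=(a',b')$, then $(a,b)=(a,z)=(a',z)$ for some $z$;\\
(iii) The quadratic form $n(q)=\langle1,a,b,ab\rangle$ depends only on
the class $q=(a,b)$;\\
(iv) There is a homomorphism $e_3$ from the cube of the fundamental
ideal of the Witt ring to $H^3(L)$ which sends
$\langle1,a\rangle\otimes\langle1,b\rangle\otimes\langle1,c\rangle$ to
$(a,b,c)$.
\end{fact}

\begin{fact}[\cite{GMS}, Part I, Section 7]\label{F:residue}
If $L=F((t))$, then $H^m(L)=H^m(F)\oplus(t)H^{m-1}(F)$, and the residue
$\partial:H^m(L)\to H^{m-1}(F)$ is the second component.
\end{fact}

\begin{fact}[\cite{GMS}, Part I, Theorem 12.3; \cite{Me1}, Proposition
2.15]\label{F:generic}
An invariant of a smooth affine group $G$ is determined by its value on
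the generic class in $H^1(k(BG),G)$. If a field $K$ is retract rational
over $k$, then $H^m_\nr(K/k)=0$ for $m\geq1$.
\end{fact}

Thus the unramified invariants of degree $m$ embed in
$H^m_\nr(k(BG)/k)$.

Now let $V$ be a finite-dimensional $\FF_2$-vector space with
$\dim V\geq2$, and let $R\subset\Lambda^2V$ be a subspace. Let $\Omega$
be the set of nonzero decomposable elements of $\Lambda^2V$. We
identify them with the planes of $V$. Let $C$ be the kernel of the
surjection $\FF_2^\Omega\to\Lambda^2V/R$. The center $\mu_2^\Omega$ of
$\SL_2^\Omega$ has character group $\FF_2^\Omega$, so it contains
$\mu=\Hom(\Lambda^2V/R,\mu_2)$. We define
$$G(V,R)=\SL_2^\Omega/\mu .$$
This group is connected and semisimple. Its center $Z$ has character
group $C$, and its adjoint group is $\PGL_2^\Omega$.

For each plane $\omega$, identify $\Hom(\omega,\mu_2)$ with a Klein
four subgroup of $\PGL_2$. Restriction embeds $\Hom(V,\mu_2)$ in
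$\PGL_2^\Omega$. Its preimage $A$ in $G(V,R)$ is a central extension of
$\Hom(V,\mu_2)$ by $Z$, hence a finite $2$-group of class at most $2$.

We call a linear map $Q:\Lambda^2V\to H^2(L)$ \emph{quaternionic} if
$Q(\omega)$ is a symbol for every $\omega\in\Omega$.

\begin{lemma}\label{L:torsor}
(i) Every $\xi\in H^1(L,G(V,R))$ defines, naturally in $L$, a
quaternionic map $Q_\xi$ which vanishes on $R$;\\
(ii) Suppose $V\subset L^\times/L^{\times2}$, and the map
$x\wedge y\mapsto(x,y)$ vanishes on $R$. Then this map is $Q_\xi$ for a
class $\xi$ which comes from a homomorphism $\Gamma_L\to A$.
\end{lemma}

\begin{proof}
A class in $H^1(L,\PGL_2^\Omega)$ is a family of symbols
$q_\omega\in H^2(L)$. Its image in $H^2(L,Z)=\Hom(C,H^2(L))$ sends
$(c_\omega)$ to $\sum c_\omega q_\omega$. This image is zero exactly
when $\omega\mapsto q_\omega$ extends to a linear map on
$\Lambda^2V/R$, which gives (i). In (ii), the Kummer homomorphism
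$\Gamma_L\to\Hom(V,\mu_2)$ defines the family $q_{x\wedge y}=(x,y)$.
The obstruction to lifting this homomorphism to $A$ is the image of the
family in $H^2(L,Z)$, and so it vanishes.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%% Section 3

\section{Nonabelian cohomology with coefficients in quotients of
$\SL_2^n$}

This section defines the invariants $I_\gamma$ and proves Theorem
\ref{criterion}. Let $Q:\Lambda^2V\to H^2(L)$ be quaternionic. By Fact
\ref{F:quaternion}(i), $Q(x\wedge y)Q(x\wedge z)=0$ for all $x,y,z$.
Hence
$$Y(x_1\wedge\dots\wedge x_{2n})=Q(x_1\wedge x_2)\cdots
Q(x_{2n-1}\wedge x_{2n})$$
defines a ring homomorphism $Y$ from the even part of the exterior
algebra of $V$ to $H^*(L)$.

By a \emph{pencil} we mean a subspace
$\ell=x\wedge E=\{0,\omega_1,\omega_2,\omega_3\}$ of $\Lambda^2V$,
where $E\subset V$ has dimension $3$ and $0\neq x\in E$. Write
$Q(\omega_1)=(w,z_1)$ and $Q(\omega_2)=(w,z_2)$. In the Witt ring,
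$\sum_in(Q(\omega_i))$ equals
$\langle1,w\rangle\otimes\langle1,z_1\rangle\otimes\langle1,z_2\rangle$.
So we may define
\begin{equation}\label{E:c}
c(\ell)=e_3\Big(\sum_{i=1}^3n(Q(\omega_i))\Big)=(w,z_1,z_2),\qquad
f(E)=\sum_{0\neq x\in E}c(x\wedge E).
\end{equation}
The first formula is valid for every choice of $w,z_1,z_2$. It shows
that $c(\ell)$ is divisible by each $Q(\omega_i)$. It follows that
$c(x\wedge E)Q(p\wedge u)=0$ for $p\in E$ and $u\in V$. Therefore
\begin{equation}\label{E:modE}
c(x\wedge E)Y(z)\ \text{ depends only on the image of $z$ in the
exterior algebra of $V/E$.}
\end{equation}

\begin{remark}
The class $f(E)$ is the invariant of a triple of quaternion algebras
studied by Sivatski \cite{Si} and by Qu\'eguiner-Mathieu and Tignol
\cite{QT}.
\end{remark}

For linearly independent $x_1,\dots,x_m\in V$, $m\geq4$, put
$$
I(x_1,\dots,x_m)=\begin{cases}
Y(x_1\wedge\dots\wedge x_m), & m\text{ even},\\
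f(\langle x_1,x_2,x_3\rangle)\,Y(x_4\wedge\dots\wedge x_m), &
m\text{ odd}.\end{cases}
$$
Given $\gamma\in\Lambda^mV$, fix an expression of $\gamma$ as a sum of
products of independent vectors, and let $I_\gamma$ be the
corresponding sum. Taking $Q=Q_\xi$, we get an invariant $I_\gamma$ of
$G(V,R)$. For the class $\xi$ of Lemma \ref{L:torsor}(ii), each of the
seven terms of $f(\langle x_1,x_2,x_3\rangle)$ equals $(x_1,x_2,x_3)$.
So in that case
\begin{equation}\label{E:value}
I_\gamma(\xi)\ \text{ is the image of $\gamma$ in $H^m(L)$.}
\end{equation}

\begin{theorem}\label{T:criterion}
Let $m\geq4$. If $\gamma\in\Lambda^mM+R\wedge\Lambda^{m-2}V$ for every
hyperplane $M$ of $V$, then the invariant $I_\gamma$ of $G(V,R)$ is
unramified.
\end{theorem}

The theorem will follow from a description of the residues.

\begin{proposition}\label{P:residue}
Let $L=F((t))$, let $Q:\Lambda^2V\to H^2(L)$ be quaternionic, and let
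$m\geq4$. There are a hyperplane $M$ of $V$ and a linear map
$\Xi:\Lambda^mV\to H^{m-1}(F)$, vanishing on $\Lambda^mM$, such that
$$\partial I(x_1,\dots,x_m)=\Xi(x_1\wedge\dots\wedge x_m)$$
for all independent $x_1,\dots,x_m$.
\end{proposition}

We prepare the proof with four lemmas. Write $Q=P+(t)\chi$, with linear
maps $P:\Lambda^2V\to H^2(F)$ and $\chi:\Lambda^2V\to H^1(F)$. A symbol
in $H^2(L)$ has the form $(a,b)$ or $(a,tb)$ with $a,b\in F^\times$. So
$P$ is quaternionic, and for $\omega\in\Omega$,
\begin{equation}\label{E:slot}
\chi(\omega)\neq0\ \Longrightarrow\ Q(\omega)=\chi(\omega)(ty),\quad
P(\omega)=\chi(\omega)(y)\quad\text{for some }y\in F^\times .
\end{equation}
In particular $\chi(\omega)P(\omega)=0$ for all $\omega\in\Omega$. We
write $Y_P$, $c_P$, $f_P$ for the classes attached to $P$, and $D$ for
the restriction of $\partial Y$ to $\Lambda^4V$. Thus
$$D(u\wedge u')=\chi(u)P(u')+\chi(u')P(u),\qquad u,u'\in\Lambda^2V.$$

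\begin{lemma}\label{L:pencil}
Let $\ell=\{0,\omega_1,\omega_2,\omega_3\}$ be a pencil.\\
(i) If $\chi|_\ell=0$, then $c(\ell)=c_P(\ell)$;\\
(ii) If $\chi|_\ell$ has kernel $\{0,\omega_3\}$, then
$\partial c(\ell)=P(\omega_3)$;\\
(iii) If $\chi|_\ell$ is injective, then
$\partial c(\ell)=\chi(\omega_1)\chi(\omega_2)$ and
$c_P(\ell)=\chi(\omega_1)P(\omega_2)$.\\
In every case $c(\ell)=Q(\omega)(z)$ for some $\omega\in\ell$ and
$z\in F^\times$.
\end{lemma}

\begin{proof}
Case (i) is clear. Put $\chi_i=\chi(\omega_i)$, and take $y_i$ as in
\eqref{E:slot} when $\chi_i\neq0$. In case (ii) we have $\chi_1=\chi_2$
and $c(\ell)=\chi_1(ty_1,ty_2)=Q(\omega_1)(y_1y_2)$. Its residue is
$\chi_1(y_1y_2)=P(\omega_3)$.

In case (iii), $\sum_iP(\omega_i)=0$ gives
$\chi_1(y_1y_3)=\chi_2(y_2y_3)$. By Fact \ref{F:quaternion}(ii), both
sides equal $\chi_1(z)=\chi_2(z)$ for some $z$. With $y=zy_3$ we get
$P(\omega_i)=\chi_i(y)$ and $Q(\omega_i)=\chi_i(ty)$ for $i=1,2$. Hence
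$c_P(\ell)=(y)\chi_1\chi_2$ and $c(\ell)=(ty)\chi_1\chi_2$.
\end{proof}

The next lemma is the key point.

\begin{lemma}\label{L:grid}
Let $W=W_1\oplus W_2\subset V$, where $W_1$ and $W_2$ are planes. If
$\chi(a\wedge b)\neq0$ for all nonzero $a\in W_1$ and $b\in W_2$, then
$D(\Lambda^4W)=0$.
\end{lemma}

\begin{proof}
The nine elements $a\wedge b$ form a $3\times3$ array. Its rows
$a\wedge W_2$ and its columns $W_1\wedge b$ are pencils on which $\chi$
is injective. Each entry lies in one row and one column, so by
\eqref{E:c} the sum of $c_P$ over the rows equals its sum over the
columns. Choose bases $a_1,a_2$ and $b_1,b_2$, and put
$u_{ij}=a_i\wedge b_j$. By Lemma \ref{L:pencil}(iii), the two sums are
\begin{align*}
\sum_{a}\chi(a\wedge b_1)P(a\wedge b_2)
&=\chi(u_{11})P(u_{22})+\chi(u_{21})P(u_{12}),\\
\sum_{b}\chi(a_1\wedge b)P(a_2\wedge b)
&=\chi(u_{11})P(u_{22})+\chi(u_{12})P(u_{21}).
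\end{align*}
Their difference is $D(u_{12}\wedge u_{21})$.
\end{proof}

\begin{lemma}\label{L:kernel}
Let $W\subset V$ have dimension $4$, with $D(\Lambda^4W)\neq0$. Then
the kernel of $\chi$ on $\Lambda^2W$ is either $\Lambda^2M_0$ for a
hyperplane $M_0$ of $W$, or $e\wedge W$ for a nonzero $e\in W$.
\end{lemma}

\begin{proof}
An indecomposable element of $\Lambda^2W$ has the form $\omega+\omega'$
with $\omega,\omega'\in\Omega$ and $\omega\wedge\omega'\neq0$. If it
lay in the kernel, we would have $\chi(\omega)=\chi(\omega')$ and
$D(\omega\wedge\omega')=\chi(\omega')P(\omega')+\chi(\omega)P(\omega)=0$.
So the kernel consists of decomposable elements. The maximal subspaces
of $\Lambda^2W$ with this property are the $3$-dimensional spaces in
the statement.

If the kernel had dimension at most $2$, it would lie in
$e_1\wedge\langle e_2,e_3\rangle$ for some basis $e_1,\dots,e_4$ of
$W$. Take $W_1=\langle e_2,e_4\rangle$ and
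$W_2=\langle e_3,e_1+e_4\rangle$. The only plane of
$\langle e_1,e_2,e_3\rangle$ which meets both $W_1$ and $W_2$ is
$\langle e_2,e_3\rangle$, and it does not contain $e_1$. So Lemma
\ref{L:grid} would apply, a contradiction.
\end{proof}

We say that $W$ is of \emph{type I} in the first case, and of
\emph{type II with vertex $e$} in the second. Let
$N=\{x\in V\,|\,\chi(x\wedge V)=0\}$.

\begin{lemma}\label{L:trichotomy}
One of the following holds.\\
(A) $D=0$;\\
(B) $\chi\neq0$, and $\chi(\Lambda^2M)=0$ for some hyperplane $M$ of
$V$;\\
(C) $N$ has codimension $3$, and $\chi$ induces an injection on
$\Lambda^2(V/N)$.
\end{lemma}

\begin{proof}
Suppose $D\neq0$. Choose a linear form on $H^3(F)$ whose composite
$\Theta$ with $D$ is nonzero. Call a $4$-dimensional subspace
\emph{good} if $\Theta$ is nonzero on it. Let $W$ be good. In a
$5$-dimensional space containing $W$, the form $\Theta$ has a
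one-dimensional radical $\langle z\rangle$, and the good hyperplanes
are those which do not contain $z$. We call such a vector $z$
\emph{adapted} to $W$. Every vector outside $W$ is congruent modulo $W$
to an adapted one.

First suppose that some good $W=\langle a\rangle\oplus M_0$ is of type
I, with kernel $\Lambda^2M_0$. Then $\chi(a\wedge h)\neq0$ for all
nonzero $h\in M_0$. Let $M$ be the hyperplane
$\{x\,|\,\Theta(x\wedge\Lambda^3M_0)=0\}$ of $V$. It is spanned by
$M_0$ and the adapted vectors. Let $z$ be adapted, and let $b,c,d$ be a
basis of $M_0$. The space $W'=\langle a,b+z,c,d\rangle$ is good. Its
kernel contains $c\wedge d$, but contains no $a\wedge h$ with
$0\neq h\in\langle c,d\rangle$. By Lemma \ref{L:kernel}, this kernel is
$\Lambda^2\langle\epsilon a+b+z,c,d\rangle$ for some
$\epsilon\in\FF_2$. Hence
$$\chi(z\wedge h)=\epsilon\chi(a\wedge h),\qquad h\in\langle c,d\rangle.$$
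Any two planes of $M_0$ meet, so $\epsilon$ does not depend on the
basis. If $\epsilon=1$, then $\chi$ vanishes identically on the good
space $\langle a+z\rangle+M_0$, which is impossible. So $\epsilon=0$,
and $\chi(M\wedge M_0)=0$.

The same argument applied to $W'$ gives a hyperplane $M'$ with
$\chi(M'\wedge\langle b+z,c,d\rangle)=0$. Both $M$ and $M'$ lie in the
proper subspace $\{x\,|\,\chi(x\wedge c)=0\}$, so $M=M'$. Therefore
$\chi(M\wedge z)=0$ for all adapted $z$, and (B) holds.

Now suppose that all good spaces are of type II. Let
$W=\langle e,b,c,d\rangle$ be good with vertex $e$. Then $\chi$ is
injective on $\Lambda^2W_0$, where $W_0=\langle b,c,d\rangle$. Let $z$
be adapted. The good space $\langle e,b+z,c,d\rangle$ has $e\wedge c$
and $e\wedge d$ in its kernel, so its vertex is $e$, and
$\chi(e\wedge z)=0$. This shows that the vertex of every good space
lies in $N$. The vertex of the good space $\langle e+z\rangle+W_0$ is
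not in $W_0$, so $z\in W_0+N$. Hence $V=W_0\oplus N$, and (C) holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:residue}]
We go through the three cases of Lemma \ref{L:trichotomy}. Classes with
zero residue form the subring $H^*(F)$ of $H^*(L)$.

\emph{Case (A).} We show that $\Xi=0$ works. By hypothesis every
product $Q(\omega_1)Q(\omega_2)$ lies in $H^*(F)$. So does every
product $Q(\omega_1)Q(\omega_2)Q(\omega_3)$. This is clear if some
$\chi(\omega_i)$ is zero, and otherwise \eqref{E:slot} shows that the
product equals $Q(\omega_1)Q(\omega_2)\chi(\omega_3)(y_2y_3)$. Hence
$\partial Y=0$ in all even degrees at least $4$. The odd degrees follow
from the last assertion of Lemma \ref{L:pencil}.

\emph{Case (B).} For even $m$ take $\Xi=\partial Y$. Let $m$ be odd.
Let $\iota:\Lambda^mV\to\Lambda^{m-1}M$ be contraction with the linear
form whose kernel is $M$. We show that $\Xi=Y_P\circ\iota$ works.

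For $h\in M$, the class $\varphi(h)=\chi(a\wedge h)$ does not depend on
$a\notin M$, and $\varphi\neq0$. Let $b,c\in M$. If $\varphi(b)\neq0$,
then $b\wedge c=b\wedge(a+c)+b\wedge a$, and \eqref{E:slot} shows that
$\varphi(b)$ divides $P(b\wedge c)$. If $\varphi(b)=0$ and
$\varphi(h)\neq0$, then $a\wedge b=a\wedge(b+h)+a\wedge h$, so
$\varphi(h)$ divides $P(a\wedge b)$ for all $a\notin M$. It then
divides $P(x\wedge b)$ for all $x\in V$. In either case $P(b\wedge c)$
is divisible by a nonzero value of $\varphi$. It follows that
\begin{equation}\label{E:kill}
\varphi(b)=0\ \Longrightarrow\ P(x\wedge b)\varphi(h)=0\ \text{ and }\
P(x\wedge b)P(h\wedge h')=0
\end{equation}
for all $x\in V$ and $h,h'\in M$.

Put $E=\langle x_1,x_2,x_3\rangle$ and $z=x_4\wedge\dots\wedge x_m$.
Suppose first that $E=\langle a,b,c\rangle$ with $a\notin M$ and
$b,c\in M$. By \eqref{E:modE} we may assume $z\in\Lambda^{m-3}M$. We
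must show that $\partial f(E)\,Y_P(z)=P(b\wedge c)Y_P(z)$. If $\varphi$
is injective on $\langle b,c\rangle$, then by Lemma \ref{L:pencil} the
four pencils $x\wedge E$ with $x\notin M$ have residue
$\varphi(b)\varphi(c)$, and the other three have residue $P(b\wedge c)$.
So $\partial f(E)=P(b\wedge c)$. Otherwise $\chi$ has rank at most $1$
on $\Lambda^2E$, and $\partial f(E)$ is a sum of classes $P(\omega)$
with $\omega\subset E$ and $\chi(\omega)=0$. Each such plane, including
$\langle b,c\rangle$, contains a nonzero vector of $\ker\varphi$. So
both sides vanish by \eqref{E:kill}.

Suppose next that $E\subset M$. If $z\in\Lambda^{m-3}M$, both sides of
the required formula are zero. Otherwise $z=a\wedge e\wedge z'$ with
$a\notin M$, $e\in M$ and $z'\in\Lambda^{m-5}M$, and the residue is
$f_P(E)\varphi(e)Y_P(z')$. As $f_P(E)$ has seven terms, it suffices to
prove that
$$c_P(b\wedge E)\varphi(e)=Y_P(b\wedge c\wedge d\wedge e)$$
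for every basis $b,c,d$ of $E$. If $\varphi(b)=0$, both sides vanish by
\eqref{E:kill}. Otherwise $\varphi(b)$ divides both $P(b\wedge c)$ and
$P(b\wedge d)$. Writing $P(b\wedge d)=\varphi(b)(s)$, we have
$c_P(b\wedge E)=P(b\wedge c)(s)$. Two ways of computing
$D(a\wedge e\wedge b\wedge c)$ give
$\varphi(e)P(b\wedge c)=\varphi(b)P(e\wedge c)$. So the left side
equals $P(b\wedge d)P(e\wedge c)$, as required.

\emph{Case (C).} Let $e,e'\in N$, and suppose
$\beta=\chi(x\wedge u)\neq0$. Since $x\wedge e=x\wedge(u+e)+x\wedge u$,
the class $\beta$ divides $Q(x\wedge e)$. Replacing $x$ by $x+e'$, we
see that it also divides $Q(e\wedge e')$. Every $Q(\omega)$,
$\omega\in\Omega$, is divisible by some such $\beta$, because a plane
with $\chi(\omega)=0$ meets $N$. Hence $Q(e\wedge e')Q(\omega)=0$. So
$Y$ vanishes on every subspace of even dimension at least $4$ which
meets $N$ in dimension at least $2$. For even $m$ we may therefore take
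$\Xi=\partial Y$, with $M$ any hyperplane containing $N$.

For odd $m$ we take $\Xi=0$. It suffices to show that
$c(x\wedge E)Q(\omega)=0$ whenever $U=E+\omega$ has dimension $5$. Note
that $\dim(U\cap N)\geq2$. If $x\in N$ or $U\cap N\not\subset E$, we
may assume by \eqref{E:modE} that $\langle x\rangle+\omega$ meets $N$.
Then, for some $p\in E$, the $4$-dimensional space
$\langle x,p\rangle+\omega$ meets $N$ in dimension at least $2$. So
$Q(x\wedge p)Q(\omega)=0$, and $Q(x\wedge p)$ divides $c(x\wedge E)$.

In the remaining case $E=\langle x,e,e'\rangle$ with
$U\cap N=\langle e,e'\rangle$, and $\omega=u\wedge u'$ with $x,u,u'$
independent modulo $N$. The class $\beta=\chi(x\wedge u)\neq0$ divides
$Q(x\wedge e)$, $Q(x\wedge e')$ and $Q(u\wedge e)$. Write
$Q(x\wedge e')=\beta(s)$ and $Q(u\wedge e)=\beta(s')$. Then
\begin{align*}
c(x\wedge E)Q(\omega)&=(s)Q(x\wedge e)Q(u\wedge u')
=(s)Q(u\wedge e)Q(x\wedge u')\\
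&=(s')Q(x\wedge e')Q(x\wedge u')=0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:criterion}]
Residues may be computed after completion, so let $L=F((t))$ and
$\xi\in H^1(L,G(V,R))$. Apply Proposition \ref{P:residue} to $Q=Q_\xi$.
Then $\partial I_\gamma(\xi)=\Xi(\gamma)$, and it remains to see that
$\Xi$ vanishes on $R\wedge\Lambda^{m-2}V$. For even $m$ this is clear,
since $\Xi=\partial Y$ and $Q(R)=0$. For odd $m$, let $x_1,x_2,x_3$ be
a basis of $E$. By linearity and \eqref{E:modE},
$$\Xi(x_1\wedge x_2\wedge x_3\wedge z)=\partial(f(E)Y(z))$$
for all $z\in\Lambda^{m-3}V$. The right side is zero for
$z\in R\wedge\Lambda^{m-5}V$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%% Section 4

\section{Unramified classes as values of invariants}

We now prove Theorems \ref{universal} and \ref{Fp}.

\begin{theorem}\label{T:universal}
Let $\alpha_1,\dots,\alpha_s\in H^*(K)$ be absolutely unramified
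classes of degrees at least $4$. There are a group $G=G(V,R)$,
unramified invariants $I_j$ of $G$, and a class $\xi\in H^1(K,G)$
coming from a homomorphism $\Gamma_K\to A$, such that
$I_j(\xi)=\alpha_j$ for all $j$.
\end{theorem}

We need a way to produce valuations. Let $T$ be a subgroup of
$K^\times$ which contains $K^{\times2}$. An element $x\notin T$ is
\emph{small} if $1-x\in T$, and \emph{rigid} if $x$ or $x^{-1}$ is
small. They cannot both be small. If all elements of the coset $xT$ are
rigid, then $T+xT\subset T\cup xT$.

\begin{lemma}\label{L:rigid}
Let $T\subset T_1\subset K^\times$ be subgroups such that every
$x\notin T_1$ is rigid. Then $K$ has a valuation ring $\OO$ with
$1+\am\subset T$, such that $\OO^\times\subset T_1$ or
$(\OO^\times T:T)\leq2$.
\end{lemma}

\begin{remark}
This lemma belongs to the theory of rigid elements of Ware \cite{Wa}
and of Arason, Elman and Jacob \cite{AEJ}. We include a proof for the
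convenience of the reader.
\end{remark}

\begin{sublemma}\label{L:ring}
Let $B\supset T$ be a subgroup such that every $x\notin B$ is rigid,
and let $S$ be the set of small elements outside $B$. If $1-xy\in T$
for all $x,y\in S$, then $K$ has a valuation ring $\OO$ with
$1+\am\subset T$ and $\OO^\times\subset B$.
\end{sublemma}

\begin{proof}
Let $x,y,z\in S$. From $1-x^2\in T$ we get $-x\in S$. Also
$x/(x-1)\in S$, since $1-x/(x-1)=(1-x)^{-1}$. The identity
$$1-x(1-y)=(1-x)\Big(1-y\cdot\frac{x}{x-1}\Big)$$
shows that $x(1-y)\in S$. So the group $U\subset T$ generated by $1-S$
satisfies $US=S$. Now
$$1-xw=(1-x)\Big(1+\frac{x(1-w)}{1-x}\Big),$$
so $1-w\in U$ implies $1-xw\in U$. Hence $1-xy$ and $1-xyz$ lie in $U$.

Put $\OO=\{a\in K\,|\,1-aS\subset U\}$. It contains $\pm1$, $S$ and
$SS$. It is closed under addition, because
$1-(a+b)x=(1-ax)(1-bx/(1-ax))$. If $a\in S$, then $a^{-1}\notin\OO$. So
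the nonzero elements of $\OO$ outside $B$ are those of $S$. If
$a\in\OO\cap B$, then $aS\subset S$, so $a\OO\subset\OO$. Together with
$SS\subset\OO$, this shows that $\OO$ is a ring.

Let $a\in K^\times$ with $a^{-1}\notin\OO$. If $a\notin B$, then
$a\in S$. If $a\in B$, then $a^{-1}x\notin S$ for some $x\in S$, so
$a=x\cdot(ax^{-1})\in SS$. In both cases $a\in\OO$ and $1-a\in T$. Thus
$\OO$ is a valuation ring with the stated properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:rigid}]
Let $g,g'$ be small elements whose cosets consist of rigid elements.
From $1-gg'=(1-g)+g(1-g')$ and symmetry we get
\begin{equation}\label{E:product}
1-gg'\in(T\cup gT)\cap(T\cup g'T).
\end{equation}
If Sublemma \ref{L:ring} applies to $B=T_1$, we are done. Otherwise
there are small $x,y\notin T_1$ with $1-z\notin T$, where $z=xy$. By
\eqref{E:product}, $xT=yT$, $z\in T$ and $1-z\in xT$.

Let $h\notin T\cup xT$, and suppose $hxT$ consists of rigid elements.
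We claim that $h$ is small if $hx$ is small, and that $h^{-1}$ is small
otherwise. If $hx$ is small, then \eqref{E:product} applied to $hx$ and
$y$ gives $1-hz\in T$. Hence
$$1-h=(1-hz)-h(1-z)\in T\cup hxT,\qquad
z(1-h)=(1-hz)-(1-z)\in T\cup xT,$$
and so $1-h\in T$. If $(hx)^{-1}$ is small, apply \eqref{E:product} to
$(hx)^{-1}$ and $x$. This proves the claim.

The claim applies to all $h\in T_1\setminus T$, so every element
outside $T$ is rigid. Take $B=T\cup xT$. If Sublemma \ref{L:ring} did
not apply to $B$, we would get a second pair $x',y'\notin B$ with the
same properties as $x,y$. The claim for $x,y$ would show that $x'/x$ is
small, and the claim for $x',y'$ would show that $x/x'$ is small. This
is impossible.
\end{proof}

\begin{lemma}\label{L:form}
Let $m\geq2$, and let $\Theta$ be a nonzero linear form on $H^m(K)$.
Suppose that $\Theta$ vanishes on all symbols with entries in some
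subgroup $T_1$ of index $2$ in $K^\times$. Then $\Theta$ vanishes on
all absolutely unramified classes.
\end{lemma}

\begin{proof}
Let $T=\{g\in K^\times\,|\,\Theta((g)H^{m-1}(K))=0\}$. If $T$ contained
some $g\notin T_1$, we could move the entries of any symbol into $T_1$
by multiplying them by $g$, without changing the value of $\Theta$. As
$\Theta\neq0$, we conclude that $T\subset T_1$.

Let $x\notin T_1$. One of $1-x$ and $1-x^{-1}$ lies in $T_1$, say the
first. Since $(1-x,x)=0$, any symbol $(1-x,a_2,\dots,a_m)$ can be
rewritten with all $a_i\in T_1$. So $1-x\in T$, and $x$ is rigid.

Let $\OO$ be given by Lemma \ref{L:rigid}. Then $\Theta$ vanishes on
symbols with an entry in $1+\am$. It also vanishes on symbols of units.
This holds by hypothesis if $\OO^\times\subset T_1$. If
$(\OO^\times T:T)\leq2$, it holds because $\Theta$ is an alternating
form on $K^\times/T$ and $m\geq2$. So $\Theta$ vanishes on every class
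which is unramified at $\OO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:universal}]
For a finite-dimensional subspace $V$ of
$\mathcal{V}=K^\times/K^{\times2}$, let $R_V$ be the kernel of
$\Lambda^2V\to H^2(K)$. Let $\alpha\in H^m(K)$ be one of the
$\alpha_j$, and lift it to $\gamma\in\Lambda^m\mathcal{V}$ by Fact
\ref{F:Milnor}. We claim that $(V,R_V,\gamma)$ satisfies the hypothesis
of Theorem \ref{T:criterion} for some $V$.

Suppose not. Then for each $V$ with $\gamma\in\Lambda^mV$ there are
linear forms $v_V$ on $V$ and $\Theta_V$ on $\Lambda^mV$ such that
$\Theta_V(\gamma)=1$, and such that $\Theta_V$ vanishes on
$\Lambda^m(\ker v_V)$ and on $R_V\wedge\Lambda^{m-2}V$. Extend these
forms to $\mathcal{V}$ and $\Lambda^m\mathcal{V}$. The duals of these
two spaces are compact, so the net $(v_V,\Theta_V)$ has a cluster point
$(v,\Theta)$. Then $\Theta(\gamma)=1$, and $\Theta$ vanishes on
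$\Lambda^m(\ker v)$ and on all multiples of the elements
$a\wedge(1-a)$. In particular $v\neq0$. By Fact \ref{F:Milnor},
$\Theta$ is a linear form on $H^m(K)$ with $\Theta(\alpha)=1$. This
contradicts Lemma \ref{L:form}, and the claim follows.

The hypothesis of Theorem \ref{T:criterion} persists when $V$ is
enlarged. So one $V$ serves for the lifts $\gamma_j$ of all the
$\alpha_j$. Take $G=G(V,R_V)$ and $I_j=I_{\gamma_j}$, and let $\xi$ be
the class in Lemma \ref{L:torsor}(ii). The $I_j$ are unramified by
Theorem \ref{T:criterion}, and $I_j(\xi)=\alpha_j$ by \eqref{E:value}.
\end{proof}

For Theorem \ref{Fp} we need one more fact.

\begin{fact}[\cite{CT1}, Section 4.1; \cite{Ke}, Theorem
7.8]\label{F:purity}
Let $X$ be a smooth variety over $k$, and let $x\in X$. Every class in
$H^m_\nr(k(X)/k)$ comes from
$H^m_{\text{\'et}}(\OO_{X,x},\ZZ/2\ZZ)$, and this group is generated by
symbols of units.
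\end{fact}

\begin{proof}[Proof of Theorem \ref{Fp}]
That (ii) implies (i) is the definition of an unramified invariant.
Assume (i), and let $K=k(X)$ with $X$ smooth and projective. Every
nonzero element of $\overline{\FF}_p$ is a root of unity. So every
valuation ring $\OO$ of $K$ contains $k$, and hence dominates a local
ring of $X$. By Fact \ref{F:purity}, $\alpha$ is a sum of symbols with
entries in $\OO^\times$. Thus $\alpha$ is absolutely unramified, and
Theorem \ref{T:universal} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%% Section 5

\section{Unramified invariants over other ground fields}

To apply Theorem \ref{T:universal} in characteristic zero, we need
nonzero absolutely unramified classes. Products of elliptic curves
provide them.

\begin{lemma}\label{L:elliptic}
Let $\mathrm{char}\,k=0$, and let $K=k(x_1,y_1,\dots,x_N,y_N)$ be the
function field of the $N$-th power of the curve $y^2+xy=x^3+x$. The
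symbols $(x_{i_1},\dots,x_{i_m})$ with $i_1<\dots<i_m$ are absolutely
unramified and linearly independent.
\end{lemma}

\begin{proof}
Let $v$ be any valuation of $K$, and let $(x,y)=(x_i,y_i)$. Suppose
$v(x)\neq0$. Then $v(x^3+x)$ equals $v(x)$ or $3v(x)$, and is less than
$2v(x)$. This forces $v(y)<v(x)$, so $v(x^3+x)=2v(y)$. Hence $v(x)$ is
always divisible by $2$, and $x$ is a unit times a square. This proves
the first assertion.

Extend the $2$-adic valuation of $\mathbb{Q}$ to $k$, with residue
field $\kappa_0$, and take the Gauss valuation on $k(x_1,\dots,x_N)$.
The equations of the $y_i$ have separable reductions, so $K$ embeds in
the strict henselization. This gives a valuation $v$ of $K$ with the
same value group as $k$. Its residue field $\kappa$ is separable
algebraic over $\kappa_0(\bar x_1,\dots,\bar x_N)$, so the $d\bar x_i$
form a basis of $\Omega^1_\kappa$.

For $c\in k^\times$ and a unit $u$, put $\delta(cu)=d\bar u/\bar u$.
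This defines a homomorphism $K^\times/K^{\times2}\to\Omega^1_\kappa$.
We have $\delta(a)\wedge\delta(1-a)=0$ for all $a\neq0,1$. Indeed, one
factor is zero if $v(a)>0$ or $v(1-a)>0$, the factors are equal if
$v(a)<0$, and otherwise both are multiples of $d\bar a$. By Fact
\ref{F:Milnor}, $\delta$ induces a map $H^m(K)\to\Omega^m_\kappa$. The
images of our symbols are linearly independent.
\end{proof}

\begin{remark}
The idea of detecting unramified classes by logarithmic forms in
residue characteristic equal to the prime under study is taken from
Bloch and Esnault \cite{BE}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{large}]
Apply Theorem \ref{T:universal} to all the symbols of degree at least
$4$ in Lemma \ref{L:elliptic}. In degree $m$ we get $\binom{N}{m}$
unramified invariants of one group $G$ whose values on $\xi$ are
linearly independent. By Fact \ref{F:generic}, their generic values are
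linearly independent in $H^m_\nr(k(BG)/k)$.
\end{proof}

\begin{corollary}
For $G$ as in Theorem \ref{large}, the field $k(BG)$ is not retract
rational over $k$.\qed
\end{corollary}

Lemma \ref{L:elliptic} also gives nonzero absolutely unramified classes
of degrees $2$ and $3$. So the vanishing theorems quoted in Section 1
show that the bound $4$ in Theorem \ref{universal} cannot be lowered.

It remains to prove Theorem \ref{sharp}. We use the following fact.

\begin{fact}[\cite{CGR}, Theorem 1.1]\label{F:finite}
A connected reductive group $G$ has a finite subgroup scheme $S$ such
that $H^1(L,S)\to H^1(L,G)$ is surjective for every field $L\supset k$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{sharp}]
The field $k$ has a nontrivial valuation $v$ with residue
characteristic not $2$. Its value group $\Delta$ is divisible, and its
residue field is algebraically closed. Choose $\nu\in k^\times$ with
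$v(\nu)>0$. Let $X$ be the $m$-th power of the elliptic curve
$y^2=x(x-\nu^2)(1-x)$. The divisor of $x$ is divisible by $2$, so
$\alpha=(x_1,\dots,x_m)$ lies in $H^m_\nr(k(X)/k)$.

Order $\Delta\times\ZZ^m$ lexicographically, and extend $v$ to
$k(x_1,\dots,x_m)$ by $v(x_i)=(v(\nu),e_i)$, where the $e_i$ form the
standard basis of $\ZZ^m$. In the henselization,
$$x_i(x_i-\nu^2)(1-x_i)=x_i^2(1-\nu^2/x_i)(1-x_i)$$
is a square. So the henselization contains $k(X)$. Let $L$ be the fixed
field, in an algebraic closure, of a Sylow $2$-subgroup of its absolute
Galois group. Then $L$ is perfect. By ramification theory
$\Gamma_L\cong\ZZ_2^m$, and the $(x_i)$ form a basis of $H^1(L)$. Hence
$\alpha_L\neq0$.

Suppose $\alpha=I(\xi)$, where $I$ is an unramified invariant of a
connected reductive or finite group $G$. By Fact \ref{F:finite},
$\xi_L$ comes from a homomorphism from $\Gamma_L$ to a finite subgroup
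of $G(k)$. Its image $B$ is an abelian $2$-group. The field $k(BB)$ is
rational, since the representations of $B$ are diagonalizable. By Fact
\ref{F:generic}, the restriction of $I$ to $B$ is zero. So
$\alpha_L=0$, a contradiction.
\end{proof}

\begin{remark}
The degeneration of elliptic curves used in this proof follows Gabber's
appendix to \cite{CT2}.
\end{remark}

\end{document}
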